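\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\AH}{\widehat{\mathcal H}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[Cyclotomic Schur duality for $\gl(m|n)$]{Cyclotomic Schur duality and canonical bases for $\gl(m|n)$ at roots of unity and in characteristic $p$}
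\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a higher level Schur duality for quantum $\gl(m|n)$ at a root of unity of odd order, and for $GL(m|n)$ in every odd characteristic: all endomorphisms of the tensor product of a Steinberg module with a tensor power of the natural module come from a cyclotomic Hecke algebra. This gives a Kazhdan--Lusztig theory in both settings. At a root of unity, the indecomposable projective modules and all decomposition numbers are described by a canonical basis in a level zero module for $\widehat{\mathfrak{sl}}_e$, and the module category has a graded diagrammatic presentation. In characteristic $p$, the $p$-canonical basis gives the characters of all tilting modules projective over the Frobenius kernel, and the irreducible characters once $p\ge 5\max(m,n)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Higher level Schur duality}

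The affine web category of Song and Wang \cite{SW1} contains the affine Hecke category. Both act on representations of a general linear Lie algebra by tensor product functors, and evaluation at a single module $K$ produces a cyclotomic quotient. The basic question is whether this evaluation is full. If it is, the category generated by $K$ is described by diagrams, and characters can be read off from canonical bases. For finite $W$-algebras over $\mathbb C$ this is the duality of Brundan and Kleshchev \cite{BK08}. The program of \cite{SW1} asks for such constructions over arbitrary rings and in super and quantum settings; cyclotomic webs at roots of unity are related to canonical bases in \cite{SW2}.

For $\gl(m|n)$ over $\mathbb C$ the picture is complete. Brundan \cite{Br} expressed the characters through canonical bases for $\mathfrak{sl}_\infty$. Brundan and Stroppel \cite{BS} explained this by a level two Hecke algebra acting on $K\otimes V^{\otimes d}$, with $K$ a Kac module; see also \cite{CLW,BLW}. The arguments of \cite{BS,BLW} truncate $\mathfrak{sl}_\infty$ to finite intervals. At a root of unity or in characteristic $p$ the residues lie on a circle, and no such truncation is available. The module being categorified has level zero and no highest weight vector. Moreover, ordinary Schur duality for $V^{\otimes d}$ can fail in characteristic $p$ \cite{CEKO}.

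\subsection{Goal}

We develop the missing theory. Fix $m,n\ge1$ and an algebraically closed field $\kk$, in one of two cases:
\begin{itemize}
\item[(Q)] $\operatorname{char}\kk=0$, and $q\in\kk$ is a primitive $e$th root of unity with $e\ge3$ odd;
\item[(M)] $\operatorname{char}\kk=p\ge3$, $q=1$ and $e=p$.
\end{itemize}
Let $\cC$ be the category of finite dimensional modules over Lusztig's form of quantum $\gl(m|n)$ in case (Q), and over the supergroup $G=GL(m|n)$ in case (M). Let $V$ be the natural module. No relation between $e$ and $m,n$ is assumed unless stated.

\subsection{A cyclotomic Schur duality}

The summands $F_i$, $E_i$ $(i\in\Z/e)$ of $-\otimes V$ and $-\otimes V^*$ give an action on $\cC$ of the Kac--Moody $2$-category $\cU$ of $\widehat{\mathfrak{sl}}_e$. In \S\ref{ss:K} we define a simple module $K$, induced from a Steinberg module of $\gl_m\oplus\gl_n$. Write $\AH_d$ for the affine Hecke algebra, degenerate in case (M).

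\begin{mainthm}[Theorem~\ref{thm:full}]\label{A}
For every $d$, the homomorphism $\AH_d\to\End_\cC(K\otimes V^{\otimes d})$ is surjective. It factors through the cyclotomic Hecke algebra of level $m+n$ with all parameters equal. More generally, if $\theta,\theta'$ are composites of the $E_i$ and $F_i$, then every homomorphism $\theta K\to\theta'K$ comes from a $2$-morphism of $\cU$.
\end{mainthm}

\subsection{Canonical bases and characters}

The classes of the standard modules $\Delta(\mu)$ span the level zero module $\mathbb M=\bigwedge^m\mathbb V\otimes\bigwedge^n\mathbb V^*$, where $\mathbb V$ is the loop module of the natural representation of $\mathfrak{sl}_e$. Let $\mathbf B_\kk$ be the basis of the negative half $U(\mathfrak n^-)$ given by the indecomposable projective modules of quiver Hecke algebras over $\kk$. It is Lusztig's canonical basis in case (Q), and the $p$-canonical basis in case (M).

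Call a tilting module \emph{large} if it is projective over the Frobenius kernel of the even part. The indecomposable ones are the modules $T(\mu)$ for $\mu$ in an explicit cone $X^{\St}$. A \emph{twist} means tensoring with a one dimensional Frobenius twisted module.

\begin{mainthm}[Theorems~\ref{thm:can} and \ref{thm:hecke}]\label{B}
The classes of the $T(\mu)$, $\mu\in X^{\St}$, are exactly the nonzero vectors $b\cdot[K]\in\mathbb M$ with $b\in\mathbf B_\kk$, together with their twists. The nonzero multiplicities $(T(\mu):\Delta(\kappa))$ are decomposition numbers of Hecke algebras of symmetric groups. They are therefore values at $1$ of parabolic affine Kazhdan--Lusztig polynomials in case (Q), and of $p$-Kazhdan--Lusztig polynomials in case (M).
\end{mainthm}

The next result is the analogue for $\gl(m|n)$ of Lusztig's character formula.

\begin{mainthm}[Theorems~\ref{thm:Q} and \ref{thm:M}]\label{C}
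In case (Q), the $T(\mu)$ are precisely the indecomposable projective modules. Hence the decomposition numbers $[\Delta(\kappa):L(\sigma)]$ are the coefficients of the canonical basis vectors in Theorem~\ref{B}. In case (M) with $p\ge5\max(m,n)$, the decomposition numbers of baby Verma modules, and so all irreducible characters, are given in the same way by the $p$-canonical basis.
\end{mainthm}

\subsection{A diagrammatic presentation}

\begin{mainthm}[Theorem~\ref{thm:pres}]\label{D}
In case (Q), the category of projective objects of $\cC$ is the additive Karoubi envelope of $\cU1_\lambda/\mathcal N$. Here $\lambda$ is the weight of $K$, and $\mathcal N$ is the radical of the pairing given by evaluating closed diagrams. In particular $\cC$ has a graded lift.
\end{mainthm}

\subsection{Earlier work and scope}

The translation functors for $GL(m|n)$ in characteristic $p$ were studied by Kujawa \cite{Ku1}. Every simple $G$-module is polynomial after a twist, so irreducible characters can in principle be extracted from Schur superalgebras, using Donkin \cite{Do01} and Brundan--Kujawa \cite{BKu}. That route does not describe projective or tilting modules or the maps between them. To our knowledge Theorems~\ref{A}--\ref{D} are new.

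The idea of applying tensor powers to a typical Kac module is from \cite{BS}. We choose a different module, one whose weight is extremal. The commutation argument behind minimal categorifications \cite{CR,Ro} then reduces fullness to the imaginary weights $d\delta$. There we use the Gelfand--Graev words of Kleshchev and Muth \cite{KM}, and a PBW count familiar from global Weyl modules and level zero extremal weight modules \cite{CP,BN}.

We do not treat $e=2$, or tilting modules that are not large. We also do not prove that the two bases $\mathbf B_\kk$ give the same characters for $p\gg0$.

\subsection{Organization}

Section~\ref{s:crit} gives a fullness criterion for categorical actions. Section~\ref{s:super} introduces $K$ and classifies large tilting modules. Theorem~\ref{A} is proved in Section~\ref{s:dual}, and Theorems~\ref{B}--\ref{D} in Section~\ref{s:char}.

\section{Categorical actions and extremal objects}\label{s:crit}

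In this section we prove the fullness criterion and apply it to the even general linear groups.

\subsection{The $2$-category}

Let $I=\Z/e$. Let $\alpha_i$ $(i\in I)$ be the simple roots of $\widehat{\mathfrak{sl}}_e$, and put $\delta=\sum_i\alpha_i$. We use a weight lattice in which the $\alpha_i$ are linearly independent. Let $R(\beta)$ be the quiver Hecke algebra of the cyclic quiver. A \emph{word} is a composite of $E_i$'s and $F_i$'s. We write $F_\bi$ or $E_\bi$ for a word with letters of one kind; its \emph{content} is the sum of the corresponding simple roots. Gradings are ignored until \S\ref{ss:pres}, and graded projective modules are taken up to shift.

We use the following facts from \cite{KL1,KL3,Ro}.
\begin{itemize}
\item[(U1)] $E_i$ and $F_i$ are biadjoint.
\item[(U2)] $E_iF_j\cong F_jE_i$ for $i\ne j$. On each weight, one of $E_iF_i$, $F_iE_i$ is the direct sum of the other and copies of the identity.
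\item[(U3)] The $2$-morphisms $F_\bi1_\lambda\to F_\bj1_\lambda$ are spanned by products of elements of $R(\beta)$ with elements of $\End(1_\lambda)$. The latter algebra is generated by dotted bubbles.
\item[(U4)] The classes of the indecomposable graded projective $R(\beta)$-modules form a basis $\mathbf B_\kk$ of $U(\mathfrak n^-)$.
\end{itemize}
In characteristic zero, $\mathbf B_\kk$ is the canonical basis \cite{VV}. A projective $R(\beta)$-module $P$ defines a summand of a sum of words $F_\bi$, which we also denote by $P$.

Each action below comes from a Heisenberg action through \cite[Theorem~A]{BSW}. Thus $\AH_d$ acts on $F^d$, where $F=\bigoplus F_i$, and the $F_i$ are the generalized eigenspaces of the dot. For each object $M$, the algebras $\AH_d$ and $\bigoplus_{\mathrm{ht}\,\beta=d}R(\beta)$ have the same image in $\End(F^dM)$, and the dots of $R(\beta)$ act nilpotently \cite{BK09,Ro}.

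\subsection{A fullness criterion}

\begin{proposition}\label{prop:crit}
Let $K$ be an object of weight $\lambda$ in a $2$-representation of $\cU$, with $\End(K)=\kk$. Suppose that each nonzero sum $\beta$ of simple roots satisfies one of the following:
\begin{itemize}
\item[(a)] $F_\bi K=0$ for all $\bi$ of content $\beta$;
\item[(b)] $E_\bi K=0$ for all $\bi$ of content $\beta$;
\item[(c)] $R(\beta)\to\bigoplus_{\bi,\bj}\Hom(F_\bi K,F_\bj K)$ is surjective.
\end{itemize}
Then $\Hom_\cU(\theta1_\lambda,\theta'1_\lambda)\to\Hom(\theta K,\theta'K)$ is surjective for all words $\theta,\theta'$. In particular, (c) holds for every $\beta$.
\end{proposition}

\begin{proof}
Call a direct sum $\theta$ of words \emph{good} if $\Hom_\cU(1_\lambda,\theta1_\lambda)\to\Hom(K,\theta K)$ is surjective. A direct sum is good if and only if its summands are. By (U1) it suffices to show that every word is good, and we may assume that its $E$'s and its $F$'s have the same content $\beta$.

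We use induction on the length, the empty word being good. By (U2) and the inductive hypothesis, exchanging an adjacent $E_i$ and $F_j$ does not affect goodness. So $\theta$ is good if either $E_\bi F_\bj$ or $F_\bj E_\bi$ is, where $E_\bi$ and $F_\bj$ are the two subwords of $\theta$. Under (a) the first kills $K$, and under (b) the second does. Under (c) the first is good by adjunction.

The last assertion follows from (U3), since $\End(1_\lambda)$ acts on $K$ by scalars.
\end{proof}

\subsection{Steinberg modules for $\gl_m$}

Let $\mathcal H_r$ be the Hecke algebra of $\mathfrak S_r$ with parameter $q^2$, with Specht modules $S^\kappa$ and simple modules $D^\nu$. Let $\epsilon_\nu$ be a primitive idempotent that is nonzero on $D^\nu$. The category $\bigoplus_r\mathcal H_r\text{-mod}$ categorifies the basic representation $V(\Lambda_0)$, with the dots given by Jucys--Murphy elements.

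\begin{lemma}\label{lem:even}
Let $V_0$ be the natural module of quantum $\gl_m$ in case (Q), or of $GL_m$ in case (M). Let $\St$ be the Steinberg module tensored with any power of the determinant. Then $\AH_d\to\End(\St\otimes V_0^{\otimes d})$ is surjective.
\end{lemma}

\begin{proof}
The partition $\sigma=(e-1)(m-1,\dots,1,0)$ is an $e$-core. Put $r=|\sigma|$. The module $S^\sigma$ is simple and projective, and its weight $\lambda$ has maximal norm among the weights of $V(\Lambda_0)$.

Suppose that $\lambda+\beta$ and $\lambda-\beta$ are both weights. Then $(\beta,\beta)\le0$, so $\beta=k\delta$ with $k\ge 0$. Since $(\lambda+k\delta,\lambda+k\delta)=(\lambda,\lambda)+2k$, we get $k=0$. Thus Proposition~\ref{prop:crit} applies to $S^\sigma$. It shows that $\epsilon_\sigma\mathcal H_{r+d}\epsilon_\sigma$ is the image of $\AH_d$, acting on the last $d$ strands.

The map $\mathcal H_{r+d}\to\End(V_0^{\otimes(r+d)})$ is surjective \cite{DCP,DPS}, and $\epsilon_\sigma V_0^{\otimes r}$ is the Steinberg module of highest weight $\sigma$. This proves the lemma for that module. Tensoring with a determinant only shifts or rescales the dots.
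\end{proof}

\section{Large tilting modules}\label{s:super}

In this section we recall the structure of $\cC$, define $K$, and classify the indecomposable large tilting modules.

\subsection{Standard modules}

Let $U$ be the Lusztig form in case (Q), and the distribution algebra of $G$ in case (M). Modules are of type $1$ and graded by $\Z^{m+n}$. The parity of a vector of weight $\mu$ is that of its \emph{odd degree} $|\mu|_1=\mu_{m+1}+\dots+\mu_{m+n}$.

We have $U=U_{-1}U_0U_1$, where $U_0$ is the even part, attached to $G_0=GL_m\times GL_n$, and $U_{\pm1}$ are (quantum) exterior algebras on the odd roots. Write $V=V_0\oplus V_1$. The odd degree splits each module into $U_0$-stable \emph{layers}. We call the layer of least odd degree the \emph{top}, and that of greatest odd degree the \emph{bottom}.

We encode a weight $\mu$ by
\[
x_r=\mu_r-r+1\quad(1\le r\le m),\qquad y_s=s-m-\mu_{m+s}\quad(1\le s\le n).
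\]
It is dominant if $x_1>\dots>x_m$ and $y_1<\dots<y_n$. For weights of equal total degree, write $\kappa<\mu$ if either $|\kappa|_1>|\mu|_1$, or the odd degrees agree and $\kappa$ is below $\mu$ in the dominance order of $G_0$.

Let $\Delta(\mu)$ be induced from the Weyl module $\Delta_0(\mu)$, with $U_1$ acting trivially. Let $\nabla(\mu)$ be its contravariant dual, and $L(\mu)$ its simple head. We use the following standard facts; see \cite{Ku1,Zu} in case (M) and \cite{Zh} in case (Q).
\begin{itemize}
\item[(S1)] $\Hom(\Delta(\mu),\nabla(\kappa))=\delta_{\mu\kappa}\kk$ and $\Ext^1(\Delta(\mu),\nabla(\kappa))=0$. This follows from the even case by Frobenius reciprocity.
\item[(S2)] A module has a $\Delta$-flag if and only if it is free over $U_{-1}$ and its $U_{-1}$-coinvariants have a Weyl filtration. So $\Delta$-flags pass to direct summands.
\item[(S3)] If $\Delta_0(\mu)$ is simple and $x_r\not\equiv y_s\pmod e$ for all $r,s$, then $\Delta(\mu)$ is simple. Indeed, the product of all odd raising and all odd lowering operators acts on the highest vector by a unit times $\prod_{r,s}[x_r-y_s]$.
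\item[(S4)] Each $G_0$-module $Y$ has a Frobenius twist $Y^{(1)}\in\cC$, on which the odd generators act by zero.
\end{itemize}
A module is \emph{tilting} if it has a $\Delta$-flag and a $\nabla$-flag.

\subsection{The categorical action}

Let $F=-\otimes V$ and $E=-\otimes V^*$. The dot is the Casimir tensor in case (M), as in \cite{SW1}, and the double braiding in case (Q). The affine oriented Brauer or skein category acts, so $\cC$ is a $2$-representation of $\cU$ by \cite{BSW}.

By the tensor identity, $F$ and $E$ preserve $\Delta$-flags and $\nabla$-flags. The module $F\Delta(\mu)$ has a flag indexed by the dominant weights obtained by raising one $x_r$ or lowering one $y_s$. The dot acts on these factors with residues $x_r$ and $y_s-1$ respectively. In terms of classes:
\begin{equation}\label{eq:rule}
\begin{minipage}{0.85\textwidth}
$F_i$ raises by one a coordinate $x_r\equiv i$, or lowers by one a coordinate $y_s\equiv i+1$; and $E_i$ makes the reverse moves.
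\end{minipage}
\end{equation}
This identifies the span of the $[\Delta(\mu)]$ with $\mathbb M$. We may compute in $\mathbb V^{\otimes m}\otimes\mathbb V^{*\otimes n}$ and antisymmetrize at the end. There $F_i^{(a)}$ moves $a$ distinct coordinates.

The weight of $L(\mu)$ for $\cU$ is determined by its total degree together with
\[
\wt(\mu)=\sum_r\varepsilon_{x_r}-\sum_s\varepsilon_{y_s}\in\Z^I .
\]
The functor $F_i$ lowers $\wt$ by $\bar\alpha_i=\varepsilon_i-\varepsilon_{i+1}$. For the standard form on $\Z^I$ we have
\begin{equation}\label{eq:norm}
|\wt(\mu)|^2\le m^2+n^2 .
\end{equation}

The dot on $Y^{(1)}\otimes M\otimes V$ is the identity of $Y^{(1)}$ tensored with the dot on $M\otimes V$. Hence $Y^{(1)}\otimes-$ commutes with all words and all $2$-morphisms.

\subsection{The module $K$}\label{ss:K}

Let $\kappa_0$ be the dominant weight with all $x_r\equiv0$ and all $y_s\equiv1\pmod e$, with consecutive differences $e$, and with
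\[
n-m<x_m\le n-m+e,\qquad n-m-e<y_n\le n-m .
\]
Put $K=\Delta(\kappa_0)$. Its top is a Steinberg module of $U_0$ tensored with determinants. By (S3), $K$ is simple, so $K=\nabla(\kappa_0)$ is tilting. Its weight $\lambda=m\varepsilon_0-n\varepsilon_1$ attains equality in \eqref{eq:norm}.

\begin{lemma}\label{lem:K}
The functor $Y\mapsto Y^{(1)}\otimes K$ is fully faithful. It sends the Weyl and dual Weyl modules of highest weight $\gamma$ to $\Delta(\kappa_0+e\gamma)$ and $\nabla(\kappa_0+e\gamma)$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is homogeneous in odd degree. By the tensor identity, $Y^{(1)}\otimes K$ is both induced and coinduced from its top $Y^{(1)}\otimes K_{\rm top}$. Both claims then reduce to the corresponding facts for the Steinberg module of $U_0$ \cite[II.3.19, II.10.5]{Ja}, \cite{An}.
\end{proof}

\subsection{Classification}

Let $X^{\St}$ be the set of weights with $x_r-x_{r+1}\ge e$ and $y_{s+1}-y_s\ge e$ for all $r,s$. The modules $\theta K$, and $Y^{(1)}\otimes K$ for tilting $Y$, are large tilting modules.

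\begin{proposition}\label{prop:T}
For each $\mu\in X^{\St}$ there is a unique indecomposable tilting module $T(\mu)$ of highest weight $\mu$. It is a summand of a twist of some $F_\bi K$. Every large tilting module is a direct sum of such modules, and so is determined by its character.
\end{proposition}

\begin{proof}
After a twist, the coordinates of $\mu$ are those of $\kappa_0$ increased by $\sigma_1\ge\dots\ge\sigma_m\ge0$ and $0\le\tau_1\le\dots\le\tau_n$. Let $\sigma'$ and $\tau'$ be the transposed partitions, and put
\[
\theta=\bigl(\cdots E_2^{(\tau'_2)}E_1^{(\tau'_1)}\bigr)\bigl(\cdots F_1^{(\sigma'_2)}F_0^{(\sigma'_1)}\bigr).
\]
By \eqref{eq:rule}, the terms of least odd degree in $[\theta K]$ are those in which every $F$ moves $x$'s and every $E$ moves $y$'s. Among them, the highest comes from always moving the largest coordinates. It is $\Delta(\mu)$, with multiplicity one. Let $T(\mu)$ be the indecomposable summand of $\theta K$ containing the weight $\mu$.

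Let $T$ be a tilting module in which $\mu$ is a maximal weight. A vector of weight $\mu$ and a dual functional give maps $\Delta(\mu)\to T\to\nabla(\mu)$ with nonzero composite. By (S1) these lift to maps $T(\mu)\to T\to T(\mu)$. Their composite is nonzero in weight $\mu$, so it is invertible, and $T(\mu)$ is a summand of $T$. This proves uniqueness.

If $T$ is large, its top is a tilting $U_0$-module projective over the Frobenius kernel. The maximal weights of such a module lie in $X^{\St}$ \cite[Lemma~E.8]{Ja}, \cite{An}. This proves the last assertion.

It remains to remove the letters $E_i$. Let $\mathcal P$ be the class of summands of sums of twists of the modules $F_\bi K$. By (U2), $E_iF_\bi K$ is a summand of the sum of $F_\bi E_iK$ and modules $F_\bj K$. So $\mathcal P$ is stable under all words, provided that $E_iK\in\mathcal P$. Now $E_iK=0$ unless $i=\pm1$. By \eqref{eq:rule}, the modules $E_{-1}K$ and $E_1K$ have the same characters as twists of
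\[
F_{e-1}^{(m-1)}F_{e-2}^{(m)}\cdots F_1^{(m)}F_0^{(m)}K
\quad\text{and}\quad
F_1^{(n-1)}F_2^{(n)}\cdots F_{e-1}^{(n)}F_0^{(n)}K .
\]
All of these are large tilting modules, so equality of characters gives isomorphisms.
\end{proof}

\section{The cyclotomic Schur duality}\label{s:dual}

In this section we verify condition (c) of Proposition~\ref{prop:crit} for $\beta=d\delta$, and deduce Theorem~\ref{A}.

\subsection{Loops}

For $a\ge1$ define the \emph{loops}
\[
A_a=F_{e-1}^{(a)}\cdots F_2^{(a)}F_1^{(a)}F_0^{(a)},\qquad
B_a=F_1^{(a)}F_2^{(a)}\cdots F_{e-1}^{(a)}F_0^{(a)} .
\]
For partitions $\sigma,\tau$ put $A_\sigma=A_{\sigma_1}A_{\sigma_2}\cdots$ and $B_\tau=B_{\tau_1}B_{\tau_2}\cdots$. Let $\bigwedge^\sigma$ and $\bigwedge^\tau$ denote the corresponding tensor products of exterior powers of the natural modules of $GL_m$ and $GL_n$.

\begin{lemma}\label{lem:loop}
We have $B_\tau A_\sigma K\cong(\bigwedge^\sigma\boxtimes\bigwedge^\tau)^{(1)}\otimes K$.
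\end{lemma}

\begin{proof}
Apply $A_a$ to $[K]$. The factor $F_0^{(a)}$ raises $a-b$ of the $x$'s and lowers $b$ of the $y$'s, for some $b$. As $e\ge3$, no $y$ then has residue $2$, so $F_1^{(a)}$ kills the term unless $b=0$. The remaining factors can move only the same $a$ coordinates. So $A_a$ adds $e$ to $a$ of the $x$'s, in all possible ways. This multiplies the character by that of $(\bigwedge^a)^{(1)}$.

Likewise $B_a$ subtracts $e$ from $a$ of the $y$'s in all possible ways. Proposition~\ref{prop:T} gives the lemma for a single loop. The general case follows because words commute with $Y^{(1)}\otimes-$.
\end{proof}

\subsection{Loops generate the imaginary weights}

\begin{proposition}\label{prop:span}
Let $P$ be an indecomposable projective $R(d\delta)$-module with $PK\ne0$. Then $P$ is a summand of $B_\tau A_\sigma$ for some $\sigma,\tau$ with $|\sigma|+|\tau|=d$.
\end{proposition}

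\begin{proof}
Work over $\mathbb Q$. Let $J\subset U(\mathfrak n^-)$ be the span of the classes of the indecomposable projectives that kill $K$. It is a left ideal, and the remaining classes form a basis of the quotient. So it suffices to show that the $[B_\tau A_\sigma]$ span $(U(\mathfrak n^-)/J)_{d\delta}$.

Let $J_0$ be the left ideal generated by the root vectors $f_\alpha$ for the real positive roots $\alpha$ with $(\lambda,\bar\alpha)\le0$. For such a root $|\lambda-\bar\alpha|^2>|\lambda|^2$, so $J_0\subset J$ by \eqref{eq:norm}. The sign of $(\lambda,\bar\alpha)$ does not depend on $m,n\ge1$, and so neither does $J_0$.

Order a PBW basis with the real root vectors having $(\lambda,\bar\alpha)>0$ on the left, the imaginary root vectors in the middle, and the generators of $J_0$ on the right. A monomial of weight $d\delta$ with no right factor has no left factor either, as one sees by pairing with $\lambda$. Thus $(U(\mathfrak n^-)/J_0)_{d\delta}$ is spanned by monomials in the commuting elements
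\[
h_{j,k}=[f_{\alpha_j},f_{k\delta-\alpha_j}],\qquad 1\le j\le e-1,\quad k\ge1 .
\]
For $2\le j\le e-2$ we have $(\lambda,\bar\alpha_j)=0$, so $h_{j,k}\in J_0$. Only $j=1$ and $j=e-1$ remain. Hence $\dim(U(\mathfrak n^-)/J_0)_{d\delta}$ is at most the number of pairs $(\sigma,\tau)$ with $|\sigma|+|\tau|=d$.

On the other hand, apply Lemma~\ref{lem:loop} with $m=n=d$. The characters of the modules $\bigwedge^\sigma\boxtimes\bigwedge^\tau$ are then linearly independent, so the $[B_\tau A_\sigma]$ are linearly independent modulo $J_0$. They therefore span modulo $J_0$, and hence modulo $J$ for every $m,n$.
\end{proof}

\subsection{Homomorphisms between loops}

\begin{proposition}\label{prop:hom}
Every homomorphism $B_\tau A_\sigma K\to B_{\tau'}A_{\sigma'}K$ comes from the quiver Hecke algebra.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:K} and \ref{lem:loop}, the space of these homomorphisms is
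\[
\textstyle\Hom_{GL_m}(\bigwedge^\sigma,\bigwedge^{\sigma'})\otimes\Hom_{GL_n}(\bigwedge^\tau,\bigwedge^{\tau'}).
\]
Since $2$-morphisms commute with $Y^{(1)}\otimes-$, horizontal composition corresponds to the tensor product. So we may treat the cases $\tau=\tau'=\emptyset$ and $\sigma=\sigma'=\emptyset$ separately.

Let $\varphi:A_\sigma K\to A_{\sigma'}K$ with $|\sigma|=|\sigma'|$, and put $N=e|\sigma|$. Both modules are summands of $K\otimes V^{\otimes N}$, cut out by idempotents of the quiver Hecke algebra. Extend $\varphi$ by zero to an endomorphism of $K\otimes V^{\otimes N}$.

The top of this module is $K_{\rm top}\otimes V_0^{\otimes N}$. An odd term of the Casimir tensor or of the $R$-matrix lowers the odd degree of one tensor factor, so it vanishes on the top. Thus $\AH_N$ acts on the top exactly as it does for $\gl_m$. Since $K_{\rm top}$ is an outer tensor product of Steinberg modules, Lemma~\ref{lem:even} gives $h\in\AH_N$ that agrees with $\varphi$ on the top.

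Multiply $h$ on both sides by the two idempotents. This gives a map $A_\sigma K\to A_{\sigma'}K$ in the image of the quiver Hecke algebra. By Lemma~\ref{lem:loop}, the top of $A_\sigma K$ has the same odd degree as that of $K$, and it generates $A_\sigma K$. So this map equals $\varphi$.

For $\varphi:B_\tau K\to B_{\tau'}K$, put $N=e|\tau|$ and use the bottom $K_{\rm bot}\otimes V_1^{\otimes N}$ instead. The odd terms vanish here too, since they also raise the odd degree of one factor. The module $K_{\rm bot}$ is again an outer tensor product of Steinberg modules, up to determinants. The algebra $\AH_N$ acts as it does for $\gl_n$, with $q$ replaced by $q^{-1}$ and up to signs on the generators, so Lemma~\ref{lem:even} applies. Finally, $B_\tau K\cong(\bigwedge^\tau)^{(1)}\otimes K$ reaches the bottom layer of $K\otimes V^{\otimes N}$. It is generated by its bottom, because $K$ is simple and $U_1$ acts trivially on Frobenius twists.
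\end{proof}

\subsection{Fullness}

\begin{theorem}\label{thm:full}
The map $\Hom_\cU(\theta1_\lambda,\theta'1_\lambda)\to\Hom_\cC(\theta K,\theta'K)$ is surjective for all words $\theta,\theta'$. The map $\AH_d\to\End_\cC(K\otimes V^{\otimes d})$ is surjective, and factors through the cyclotomic quotient of level $m+n$ with all parameters of residue $0$.
\end{theorem}

\begin{proof}
Suppose that $\beta$ satisfies neither (a) nor (b) of Proposition~\ref{prop:crit}. Then $\lambda+\bar\beta$ and $\lambda-\bar\beta$ both satisfy \eqref{eq:norm}. Adding the two inequalities gives $\bar\beta=0$, so $\beta=d\delta$.

Decompose the words $F_\bi$ of this content into indecomposable projectives. By Proposition~\ref{prop:span}, each summand that does not kill $K$ is a summand of some $B_\tau A_\sigma$. So (c) holds by Proposition~\ref{prop:hom}, and Proposition~\ref{prop:crit} gives both surjectivity statements.

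Finally, $K\otimes V=F_0K$ is tilting with $m+n$ distinct standard factors. Its endomorphism algebra thus has dimension $m+n$. The nilpotent part of the dot therefore has vanishing $(m+n)$th power.
\end{proof}

\section{Canonical bases and characters}\label{s:char}

In this section we deduce the character formulas and the presentation of $\cC$.

\subsection{Tilting characters}

\begin{theorem}\label{thm:can}
Let $P$ be an indecomposable projective module for a quiver Hecke algebra. Then $PK$ is zero or an indecomposable large tilting module, with class $[P]\cdot[K]\in\mathbb M$. The nonzero modules $PK$ are pairwise non-isomorphic, and every $T(\mu)$ is a twist of one of them.
\end{theorem}

\begin{proof}
The dots act nilpotently, so $R(\beta)$ acts on $\bigoplus F_\bi K$ through a finite dimensional graded quotient $\bar R$. A primitive homogeneous idempotent of a finite dimensional graded algebra is primitive in the ungraded sense. Two such idempotents that are inequivalent up to shift remain inequivalent when the grading is forgotten.

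By Theorem~\ref{thm:full}, $\End(\bigoplus F_\bi K)$ is a quotient of $\bar R$. Under a surjection of finite dimensional algebras, a primitive idempotent maps to zero or to a primitive idempotent, and the surviving inequivalent ones stay inequivalent. This proves the first two assertions. The last follows from Proposition~\ref{prop:T}.
\end{proof}

\subsection{Kazhdan--Lusztig polynomials}

For a partition $\kappa$ with $\kappa_{m+1}\le n\le\kappa_m$, let $\kappa^\natural$ be the weight whose first $m$ entries are $\kappa_1,\dots,\kappa_m$ and whose last $n$ entries form the transpose of $(\kappa_{m+1},\kappa_{m+2},\dots)$. In the coordinates of $\kappa^\natural$,
\[
\{\kappa_r-r+1\}_{r\ge1}=\{x_1,\dots,x_m\}\cup\bigl(\Z_{\le n-m}\setminus\{y_1,\dots,y_n\}\bigr).
\]
The inequalities in \S\ref{ss:K} show that $\kappa_0=\rho^\natural$ for a partition $\rho$ whose set is stable under subtracting $e$. So $\rho$ is an $e$-core. Call an $e$-regular partition $\nu$ \emph{admissible} if the projective cover of $D^\nu$ is a summand of a module induced from $S^\rho$.

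\begin{theorem}\label{thm:hecke}
For admissible $\nu$, the module $\epsilon_\nu V^{\otimes|\nu|}$ is zero or an indecomposable large tilting module. Its class is
\[
\sum_{\kappa\supseteq\rho,\ \kappa_{m+1}\le n}[S^\kappa:D^\nu]\,[\Delta(\kappa^\natural)] .
\]
Every $T(\mu)$ is a twist of such a module.
\end{theorem}

\begin{proof}
Lift $\epsilon_\nu$ to a complete discrete valuation ring over whose fraction field the Hecke algebra is split semisimple. Super Schur duality \cite{BR,Mi} gives
\[
\ch\epsilon_\nu V^{\otimes|\nu|}=\sum_\kappa[S^\kappa:D^\nu]\,hs_\kappa ,
\]
where $hs_\kappa$ is the hook Schur function. By \cite{BR}, $hs_\kappa=0$ if $\kappa_{m+1}>n$, and $hs_\kappa=\ch\Delta(\kappa^\natural)$ if $\kappa_{m+1}\le n\le\kappa_m$.

For $\nu=\rho$ this shows that $\epsilon_\rho V^{\otimes|\rho|}$ has the character of the simple module $K$, so it is isomorphic to $K$. For admissible $\nu$, only partitions $\kappa\supseteq\rho$ occur, by the branching rule. This gives the stated class.

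The dots on $K\otimes V^{\otimes d}$ are Jucys--Murphy elements. By Theorem~\ref{thm:full}, $\epsilon_\rho\mathcal H_{|\rho|+d}\epsilon_\rho$ therefore surjects onto $\End(K\otimes V^{\otimes d})$. Its primitive idempotents are the $\epsilon_\nu$ with $\nu$ admissible. We conclude as in Theorem~\ref{thm:can}.
\end{proof}

In case (Q), the numbers $[S^\kappa:D^\nu]$ are values at $1$ of parabolic affine Kazhdan--Lusztig polynomials, computed by the Lascoux--Leclerc--Thibon algorithm \cite{Ar}. In case (M), they are the standard multiplicities of tilting modules for a general linear group \cite{Do93}. These are values at $1$ of antispherical $p$-Kazhdan--Lusztig polynomials, for every $p$ \cite{RW}. This completes the proof of Theorem~\ref{B}.

\subsection{Irreducible characters at a root of unity}

\begin{theorem}\label{thm:Q}
In case (Q), the $T(\mu)$ with $\mu\in X^{\St}$ are the indecomposable projective objects of $\cC$. If $\sigma$ is the least weight with $(T(\mu):\Delta(\sigma))\ne0$, then $T(\mu)$ is the projective cover of $L(\sigma)$, and
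\[
[\Delta(\kappa):L(\sigma)]=(T(\mu):\Delta(\kappa))\qquad\text{for all dominant }\kappa .
\]
\end{theorem}

\begin{proof}
The simple modules of weight $\lambda$ are the $L(\kappa_0+e\gamma)$. Rational $G_0$-modules are semisimple in characteristic zero, so by Lemma~\ref{lem:K} each of these is both standard and costandard. By (S1), the summand of $\cC$ that they generate is semisimple. Hence $K$ is projective and injective. So is every $T(\mu)$, by Proposition~\ref{prop:T}.

Conversely, each simple module is a quotient of $U\otimes_{U_0}P_0$ for some projective $U_0$-module $P_0$. This induced module is projective. It has a $\Delta$-flag, because projective $U_0$-modules form a tensor ideal of tilting modules \cite{An}. So all projectives have $\Delta$-flags, and dually all injectives have $\nabla$-flags. Projectives and injectives coincide, since $\cC$ is rigid. Thus every indecomposable projective is a large tilting module, and so is some $T(\mu)$.

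If $T(\mu)$ covers $L(\sigma)$, then (S1) gives
\[
(T(\mu):\Delta(\kappa))=\dim\Hom(T(\mu),\nabla(\kappa))=[\Delta(\kappa):L(\sigma)] .
\]
The least $\kappa$ for which this is nonzero is $\sigma$.
\end{proof}

The decomposition matrix is unitriangular, so it determines all irreducible characters.

\subsection{Irreducible characters in characteristic $p$}

Assume case (M). Let $G_1$ be the Frobenius kernel of $G$, which contains the odd part, and let $\mathsf T$ be the diagonal torus. The simple $G_1$-modules are the restrictions of the simple $G$-modules of restricted highest weight \cite{Ku2}. The projective cover $Q(\sigma)$ of the simple $G_1\mathsf T$-module $\widehat L(\sigma)$ is filtered by baby Verma modules $Z(\kappa)$, and
\begin{equation}\label{eq:rec}
(Q(\sigma):Z(\kappa))=[Z(\kappa):\widehat L(\sigma)]
\end{equation}
by \cite{HN}. Let $X^{\St}_1\subset X^{\St}$ consist of the weights whose consecutive differences are less than $2p$.

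\begin{theorem}\label{thm:M}
Suppose $p\ge5\max(m,n)$. Up to tensoring with characters of $\mathsf T^{(1)}$, the indecomposable projective $G_1\mathsf T$-modules are the restrictions of the $T(\mu)$ with $\mu\in X_1^{\St}$. Hence the multiplicities \eqref{eq:rec} are obtained by expanding the characters of Theorem~\ref{thm:can} in baby Verma characters.
\end{theorem}

\begin{proof}
Let $\mu\in X_1^{\St}$ and $T=T(\mu)$. Let $T_0$ be the indecomposable tilting $G_0$-module of highest weight $\mu$, tensored with $(\bigwedge^{mn}(V_0\otimes V_1^*))^{-1}$. The module $U\otimes_{U_0}T_0$ is also coinduced. It is tilting, since exterior powers of $V_0\otimes V_1^*$ are tilting for $G_0$, and its highest weight is $\mu$. So $T$ is a summand of it. In particular $T$ is projective over $G_1$, and each weight $\nu$ of $T$ satisfies
\[
\nu_i-\nu_j\le(2p-2)(m-1)+2n\qquad(i,j\le m).
\]

Regard $\End_{G_1}(T)$ as a module over $G/G_1\cong G_0^{(1)}$. As $p>4n$, its weights $\gamma$ satisfy $\gamma_i-\gamma_j\le4(m-1)$ for $i,j\le m$. The analogous bound holds for the last $n$ coordinates. So its dominant weights lie in the closure of the lowest alcove, and it is semisimple by the linkage principle.

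The quotient of $\End_{G_1}(T)$ by its radical is $\prod_\sigma\End(M_\sigma)$, where $\sigma$ runs over the restricted weights and $M_\sigma=\Hom_{G_1}(T,L(\sigma))^*$. By semisimplicity, the local algebra $\End_G(T)$ surjects onto $\prod_\sigma\End_{G/G_1}(M_\sigma)$. So only one $M_\sigma$ is nonzero, and it is indecomposable. Its weights obey the same bounds, so it is simple, say of highest weight $\gamma$.

Now $\ch T=\ch Q(\sigma)\cdot\ch M_\sigma^{(1)}$. The character of $Q(\sigma)$ is invariant under the Weyl group and divisible by the Steinberg character, so its highest weight lies in $X^{\St}$. Since $\mu\in X_1^{\St}$, the weight $\gamma$ is constant on each of the two blocks. Thus $\dim M_\sigma=1$, and $T$ is indecomposable over $G_1\mathsf T$.

The weights in $X_1^{\St}$ represent all $p^{m+n}$ classes modulo $p\Z^{m+n}$. This is also the number of simple $G_1$-modules, so every indecomposable projective occurs.
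\end{proof}

\subsection{The presentation}\label{ss:pres}

Assume case (Q), and restore the grading on $\cU$. Let $\mathrm{ev}:\End(1_\lambda)\to\kk$ be the homomorphism that kills all elements of positive degree. A $2$-morphism $f:\theta1_\lambda\to\theta'1_\lambda$ corresponds by adjunction to $\tilde f:1_\lambda\to\theta^*\theta'1_\lambda$. Let $\mathcal N$ consist of those $f$ such that
\[
\mathrm{ev}(g\circ\tilde f)=0\qquad\text{for all }g:\theta^*\theta'1_\lambda\to1_\lambda .
\]
These subspaces are homogeneous.

\begin{theorem}\label{thm:pres}
The kernel of evaluation at $K$ is $\mathcal N$. Evaluation identifies the additive Karoubi envelope of $\cU1_\lambda/\mathcal N$, with the grading forgotten, with the category of projective objects of $\cC$.
\end{theorem}

\begin{proof}
For each $i$, consider the generating series of clockwise and of counterclockwise bubbles acting on $K$. Both are Laurent polynomials, because the dots are nilpotent. Their product is a nonzero constant, by the infinite Grassmannian relation. So both are monomials, and $\End(1_\lambda)$ acts on $K$ through $\mathrm{ev}$.

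If $f$ acts by zero, then $f\in\mathcal N$. Otherwise $\tilde f$ gives a nonzero map $K\to\theta^*\theta'K$. This map splits, since $K$ is simple and injective. By Theorem~\ref{thm:full} a left inverse comes from some $2$-morphism $g$, so $f\notin\mathcal N$. The induced functor on $\cU1_\lambda/\mathcal N$ is therefore fully faithful.

By Lemma~\ref{lem:loop}, the loops $A_m$ and $B_n$ twist $K$ by the two determinants. By adjunction, the inverse twists of $K$ are summands of the adjoint words applied to $K$. So every twist of $K$ is a summand of some $\theta K$. By Proposition~\ref{prop:T} and Theorem~\ref{thm:Q}, the same is true of every indecomposable projective.
\end{proof}

\end{document}
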